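\documentclass{amsart}
\usepackage{amssymb,amsmath,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ty}{\tilde y}
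\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\operatorname{Leb}}

\begin{document}

\title[A sharp embedding theorem for singular delay equations]{Singular stochastic delay equations driven by fractional Brownian motion: A sharp embedding theorem and finite-dimensional reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{rough paths, stochastic delay differential equations, fractional Brownian motion, random dynamical systems, Takens embedding, Lyapunov dimension}
\subjclass[2020]{60L20, 34K50, 37H15, 37C45, 60G22}

\begin{abstract}
We ask how many measurements determine a stationary solution of a stochastic delay equation once the noise is known. The equations are of Mackey--Glass type, have a discrete delay in the diffusion term, and are driven by a fractional Brownian motion with Hurst parameter $H\in(\frac13,\frac12]$. Under an explicit ellipticity condition on the two-point motion, the answer is given by the Lyapunov exponents, provided the top one is not zero. If $\lambda_1+\dots+\lambda_m<0$, then $m$ scalar samples taken at any distinct times almost surely determine the whole trajectory. The reconstruction is H\"older continuous with every exponent below one on sets of almost full measure. If $\lambda_1+\dots+\lambda_m>0$, the samples have a density and leave an uncertainty of dimension $D-m$, where $D$ is the Lyapunov dimension. This is a Takens theorem with the optimal embedding dimension, for a prescribed equation and prescribed observations. The proof also yields the Kaplan--Yorke formula for these equations.
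\end{abstract}

\maketitle

\section*{Introduction}

A delay differential equation evolves on a space of paths, but a measurement of it is a finite list of numbers. Nonlinear time series analysis rests on the expectation that such a list can identify the state. The Mackey--Glass equation has been its test case since Farmer \cite{Far82} computed Lyapunov spectra and dimensions for it. Two questions lie behind this expectation: how many degrees of freedom survive in the long run, and how many measurements does it take to read them off? We answer both for the equation
\begin{align}\label{eq:intro}
\d y_t=\big(Ay_t+f(y_{t-r})\big)\,\d t+G(y_{t-r})\,\d B_t
\end{align}
in $\R^n$, where $B$ is a $d$-dimensional fractional Brownian motion (fBm).

Equations with a discrete delay in the diffusion term are called \emph{singular}. In general they have no continuous stochastic semiflow on a fixed path space \cite{Moh86}. They were solved with rough paths by Neuenkirch, Nourdin and Tindel \cite{NNT08}. Ghani Varzaneh, Riedel and Scheutzow \cite{GVRS22} showed in the Brownian case that they generate cocycles on fields of Banach spaces. Ghani Varzaneh and Riedel \cite{GVR24} extended this to fractional noise, and obtained a Lyapunov spectrum $\lambda_1\ge\lambda_2\ge\dots$, invariant manifolds and stability criteria. These results describe a neighbourhood of one trajectory. The statistical picture is carried by the \emph{sample measure} $\mu_\omega$, the conditional law of a stationary solution given the noise $\omega$. Our subject is the image of $\mu_\omega$ under a \emph{sampling map}
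\begin{align}\label{eq:pi}
\pi(y)=\big(\langle p_1,y_{t_1}\rangle,\dots,\langle p_m,y_{t_m}\rangle\big),\qquad t_1<\dots<t_m,\quad p_l\in\R^n,\ |p_l|=1 .
\end{align}

Takens \cite{Tak81} and Sauer, Yorke and Casdagli \cite{SYC91} proved that an attractor is embedded by generic delay observations whose number exceeds twice its dimension. There are versions for systems with a known random forcing \cite{SBDH03} and for infinite-dimensional systems \cite{FR01,Rob05}. Schroer, Sauer,  Ott and Yorke \cite{SSOY98} conjectured that half as many observations suffice if a null set is ignored. Rigorous results of this kind are due to Bara\'nski, Gutman and \'Spiewak \cite{BGS20,BGS22}. All these theorems require a generic observable or generic observation points, and they take the dimension as an input.

That input should be computable from the Lyapunov spectrum. Kaplan and Yorke \cite{KY79} proposed the value
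\begin{align}\label{eq:KY}
D=m_*+\frac{\lambda_1+\dots+\lambda_{m_*}}{|\lambda_{m_*+1}|},\qquad m_*=\max\{k\ge0:\lambda_1+\dots+\lambda_k\ge0\}.
\end{align}
It is an upper bound in great generality \cite{Led81,Thi87}. Ledrappier and Young \cite{LY88} proved equality for independent, sufficiently random diffeomorphisms of a compact manifold. We know of no published proof of equality for a delay equation or for fractional noise. Recent work in these directions concerns the existence of invariant measures \cite{BGVL26} and synchronization \cite{BGV26}.

We assume that the two-point motion of \eqref{eq:intro} is elliptic off the diagonal (Assumption \ref{ass}). For $n=1$, the noise $\epsilon\,\d B^1_t+\epsilon\arctan(y_{t-r})\,\d B^2_t$ qualifies for every $\epsilon>0$. If $\lambda_1\neq0$, our results are the following.
\begin{itemize}
\item If $\lambda_1+\dots+\lambda_m<0$, then for \emph{every} choice of the $t_l$ and $p_l$, the map $\pi$ is almost surely injective on a set of complete trajectories of full $\mu_\omega$-measure. On sets of almost full measure, its inverse is $\alpha$-H\"older for any $\alpha<1$ (Theorem \ref{thm:main}(i)).
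\item If $\lambda_1+\dots+\lambda_m>0$, then for every such choice the samples have a density, and the conditional measures given the samples have dimension $D-m>0$ (Theorem \ref{thm:main}(ii)).
\item The sampled process obeys a closed random difference equation in $\R^m$ in the first case, and does not in the second (Corollary \ref{cor:reduction}).
\item The measure $\mu_\omega$ has dimension $D$. On sets of almost full measure, the $L^2$-distance on any later time interval, however short, is equivalent to the distance in the state space (Theorem \ref{thm:dim}).
\end{itemize}
Stationary solutions exist when the linear part is stable, and both cases occur for every $m$ (Section \ref{sec:examples}). We do not treat the borderline cases $\lambda_1=0$ and $\lambda_1+\dots+\lambda_m=0$. Compared with \cite{GVR24}, we allow only one discrete delay, and the nonlinearities act on the delayed variable alone.

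The proof sorts pairs of solutions by the last time at which they were far apart. Shortly after that time we perturb the noise in a way that moves one solution and leaves the other, together with its later linearization, unchanged. This bounds the probability of a close approach by a product over the Lyapunov exponents. The singular noise term makes a sudden collapse of the difference an event of infinite codimension. As a result, exceptional pairs are so rare that they can be removed by discarding a small set of \emph{points}.

Several ideas are borrowed. Sorting by separation time is the transversality method for self-affine sets \cite{Fal88,JPS07}. Noise directions that one solution does not see are the redundant noise of \cite{ELJL10}. Non-degeneracy of the two-point motion already appears in \cite{LY88}. Conditional Gaussianity was used for lower bounds on the growth of a singular delay equation in \cite{Sch13}. The last step follows the projection and slicing theorems of Marstrand and Mattila \cite{Mat95} and their injective counterparts \cite{BGS20}.

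Section \ref{sec:prelim} fixes the setting, and Section \ref{sec:spectrum} studies the linearized equation. Section \ref{sec:upper} gives the upper bound for the dimension. Section \ref{sec:two} contains the estimates for the two-point motion. The main theorems are proved in Section \ref{sec:main}, and Section \ref{sec:examples} provides examples. The appendix records a lemma on local dimensions.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Notation and basic definitions}
\begin{itemize}
\item The constants $C,c>0$ may change from line to line, and $a\lesssim b$ means $a\le Cb$. We write $w_{s,t}=w_t-w_s$ and $[\,\cdot\,]_\alpha$ for H\"older seminorms.
\item By self-similarity we take $r=1$. The intervals $J_j=[j-1,j]$, $j\in\Z$, are called \emph{windows}, and $w^{(j)}$ is the restriction of $w$ to $J_j$. Intervals always have positive length.
\item A measure $\mu$ on a pseudometric space has \emph{dimension} $a$ if $\log\mu(B(x,\eps))/\log\eps\to a$ as $\eps\to0$ for $\mu$-almost every $x$.
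\item A property holds \emph{on large sets} for a probability measure if it holds on Borel sets of measure arbitrarily close to one.
\end{itemize}

\subsection{Rough delay equations}
The following assumption is in force throughout.

\begin{assumption}\label{ass}
We have $\frac13<\beta<\gamma<H\le\frac12$, and $f(v)=A_1v+f_0(v)$ with matrices $A,A_1$. The functions $f_0\colon\R^n\to\R^n$ and $G\colon\R^n\to L(\R^d,\R^n)$ are of class $C^4_b$. There are $c,q>0$ such that
\begin{align}\label{eq:ell}
|G(v)^{\top}p+G(\tilde v)^{\top}\tilde p|\ge c\,(1+|v|+|\tilde v|)^{-q}\,|v-\tilde v|\,(|p|+|\tilde p|)\qquad\text{for all }v,\tilde v,p,\tilde p\in\R^n .
\end{align}
\end{assumption}

Taking $\tilde p=-p$ and letting $\tilde v\to v$ gives
\begin{align}\label{eq:g}
g(v):=\min_{|w|=|p|=1}|(DG(v)w)^{\top}p|\gtrsim(1+|v|)^{-q}.
\end{align}
For $v\ne\tilde v$, the pseudoinverse of the matrix with block rows $G(v)$, $G(\tilde v)$ provides $R(v,\tilde v)\in L(\R^n,\R^d)$ with
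\begin{align}\label{eq:R}
G(v)R=0,\qquad G(\tilde v)R=\mathrm{Id},\qquad |R|\lesssim(1+|v|+|\tilde v|)^q/|v-\tilde v| .
\end{align}

A delayed rough path $\bX=(X,\mathbb X)$ consists of a locally $\gamma$-H\"older path and its delayed area $\mathbb X_{s,t}$, which stands for $\int_s^tX_{s-1,v-1}\otimes\d X_v$. We put $\|\bX\|_j=[X]_\gamma+[\mathbb X]_{2\gamma}$ on $J_j$. For $\alpha\in[\beta,\gamma]$, a path is \emph{$\alpha$-controlled} on $J_j$ if $w_{s,t}=w'_sX_{s,t}+w^\#_{s,t}$ and
\[
\|w\|_{\alpha,j}=\|w\|_\infty+\|w'\|_\infty+[w']_\alpha+[w^\#]_{2\alpha}<\infty .
\]
We abbreviate $\|w\|_j=\|w\|_{\beta,j}$. If $\varphi$ is $\alpha$-controlled by $X_{\cdot-1}$, its rough integral satisfies
\begin{align}\label{eq:sew}
\Big|\int_s^t\varphi\,\d\bX-\varphi_sX_{s,t}-\varphi'_s\mathbb X_{s,t}\Big|\lesssim[\varphi^\#]_{2\alpha}[X]_\gamma|t-s|^{2\alpha+\gamma}+[\varphi']_\alpha[\mathbb X]_{2\gamma}|t-s|^{\alpha+2\gamma},
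\end{align}
see \cite{NNT08} or \cite[Theorem 1.5]{GVR24}. A \emph{solution} is a continuous path $y$ that is $\gamma$-controlled on every window, with $y'=G(y_{\cdot-1})$, and satisfies
\begin{align}\label{eq:main}
y_t=e^{(t-a)A}y_a+\int_a^te^{(t-s)A}\big(f(y_{s-1})\,\d s+G(y_{s-1})\,\d\bX_s\big),\qquad a\le t\le a+1 .
\end{align}
This formula determines $y$ window by window. We set
\[
\cN_j=\cN_j(\bX,y)=2+\|\bX\|_j+\|\bX\|_{j-1}+\|y\|_{\gamma,j}+\|y\|_{\gamma,j-1}.
\]

\begin{lemma}\label{lem:lin}
Let $K\ge2$ bound $\|\bX\|_j$, $\|\bX\|_{j+1}$, $\sup_{J_j}|P|$ and $\|Q\|_j$. Let $w$ solve on $J_{j+1}$
\begin{align}\label{eq:lin}
\d w_t=(Aw_t+P_{t-1}w_{t-1})\,\d t+Q_{t-1}w_{t-1}\,\d\bX_t+\d Z_t .
\end{align}
\begin{itemize}
\item[(i)] We have $\|w\|_{j+1}\lesssim K^c(\|w\|_j+[Z]_{2\beta})$. If $Z=0$, then $\|w\|_{\gamma,j+1}\lesssim K^c\|w\|_j$.
\item[(ii)] Changing $(P,Q)$ by at most $\epsilon\le1$ in the above norms changes $w^{(j+1)}$ by at most $C\epsilon K^c\|w\|_j$.
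\item[(iii)] With $\vartheta=1-\beta/\gamma$, every controlled path satisfies $\|w\|_j\lesssim K(\|w\|_\infty+\|w'\|_\infty)^\vartheta\|w\|_{\gamma,j}^{1-\vartheta}$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i) and (ii), apply \eqref{eq:sew} with $\alpha=\beta$ to the variation of constants formula. Note that $\beta$-controlled paths are $\gamma$-H\"older, and that $2\beta+\gamma>1>2\gamma$. Part (iii) is H\"older interpolation applied to $w'$ and $w^\#$.
\end{proof}

By (iii) and the Arzel\`a--Ascoli theorem, the set $\{\|w\|_{\gamma,j}\le K\}$ is covered by a number of $\epsilon$-balls for $\|\cdot\|_j$ that depends only on $K$ and $\epsilon$.

The \emph{linearization} along $y$ is \eqref{eq:lin} with $P=Df(y)$, $Q=DG(y)$ and $Z=0$. Let $\psi_j$ be the map $w^{(j)}\mapsto w^{(j+1)}$ that it defines. The difference of two solutions solves \eqref{eq:lin}, with $Df$ and $DG$ averaged over the segment joining them. Composition with a $C^3_b$ function is locally Lipschitz on controlled paths, with polynomial constants \cite[Chapter 7]{FH20}. Hence, if $y,\ty,\hat y$ are solutions with $\cN_{j+1}\le K$, and $z=\ty-y$, $w=\ty-\hat y$, then
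\begin{align}
\|z\|_{j+1}&\lesssim K^c\|z\|_j,\qquad \|z\|_j\lesssim K^c\sup_{[j-2,j]}|z|^\vartheta,\label{eq:lip}\\
\|w^{(j+1)}-\psi_jw^{(j)}\|&\lesssim K^c\big(\|\ty-y\|_j+\|\hat y-y\|_j\big)\|w\|_j .\label{eq:taylor}
\end{align}

\subsection{Fractional noise and stationary solutions}
Let $W$ be a two-sided Brownian motion in $\R^d$ on its canonical space $\Omega$, and let
\[
B_t=c_H\int\big((t-s)_+^{H-1/2}-(-s)_+^{H-1/2}\big)\,\d W_s .
\]
The lift $\bB=(B,\mathbb B)$ has moments of all orders. It is the limit in probability of the lifts of one-sided mollifications of $B$; see \cite[Section 2]{GVR24}, and \cite[Section 2]{GVRS22} for $H=\frac12$.

Let $u$ be bounded and supported in an interval of length at most $3$. Let $\cK u$ be the multiple of the Riemann--Liouville integral $I_+^{1/2-H}u$ for which adding $\int\cK u$ to $W$ adds $\int u$ to $B$. The operator $\cK$ is causal. Its Fourier multiplier has modulus $c|\xi|^{H-1/2}$, which is locally square integrable and bounded at infinity. Therefore
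\begin{align}\label{eq:CM}
\|\cK u\|_{L^2(\R)}\lesssim\|u\|_{L^2}.
\end{align}
By continuity of the Young integral, the lift of $B+\int u$ is the translate $T_u\bB$, whose additional cross integrals are Young integrals. The paths controlled by $X$ and by $X+\int u$ are the same, their norms differ by a factor of at most $1+\|u\|_\infty$, and
\[
\int\varphi\,\d T_u\bX=\int\varphi\,\d\bX+\int\varphi u\,\d t .
\]

The next definition follows \cite{Hai05}. We write $\theta$ for the shift by one unit of time.

\begin{definition}\label{def:stat}
A \emph{stationary solution} is a $\theta$-invariant ergodic probability measure $\P$ on $\Omega\times C(\R,\R^n)$ with the following properties. The path $y$ solves \eqref{eq:main} for $\bB$ on $\R$, we have $\E\cN_0<\infty$, and $W$ is a Brownian motion for the filtration generated by $y$ and the increments of $W$. The conditional laws $\mu_\omega$ of $y$ given $W=\omega$ are its \emph{sample measures}.
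\end{definition}

We fix a stationary solution. Then $\mu_{\theta\omega}=\theta_*\mu_\omega$, and the marginal of $\mu_\omega$ on $(-\infty,t]$ depends only on the increments of $W$ before time $t$.

A \emph{pair} consists of $y$ and a second process $\ty$ such that:
\begin{itemize}
\item both are adapted to a filtration $(\cF_t)$ for which $W$ is a Brownian motion;
\item $\ty$ is $\gamma$-controlled on every window, with derivative $G(\ty_{\cdot-1})$;
\item $\ty$ solves \eqref{eq:main} on $[-b,\infty)$ for some $b\in\N\cup\{\infty\}$.
\end{itemize}
We always write $z=\ty-y$. The \emph{independent pair} has conditional law $\mu_\omega\otimes\mu_\omega$ and $b=\infty$.

\section{Gaussian estimates and the Lyapunov spectrum}\label{sec:spectrum}

\begin{lemma}\label{lem:gauss}
Let $a<t\le a+1$. Let $\varphi\colon[a,t]\to\R^d$ be $\cF_a$-measurable and controlled by $B_{\cdot-1}$ on each window. Given $\cF_a$, integrals $Y=\int_a^t\varphi\cdot\d\bB$ of this kind are jointly Gaussian, and $\operatorname{Var}(Y\mid\cF_a)\ge c\int_a^t|\varphi|^2$.
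\end{lemma}

\begin{proof}
The mollified increments and delayed areas on $[a,t]$ are affine in the increments of $W$ after $a$, with $\cF_a$-measurable coefficients. So $Y$, as a limit of compensated Riemann sums, is conditionally Gaussian jointly with these increments. Let $u$ be $\varphi$ extended by zero. The conditional covariance of $\varphi_sB_{s,s'}+\varphi'_s\mathbb B_{s,s'}$ with $\int\cK u\,\d W$ is $\int_s^{s'}(\varphi_s+\varphi'_sB_{s-1,v-1})\cdot u_v\,\d v$. In the limit, the covariance of $Y$ with $\int\cK u\,\d W$ is $\int|\varphi|^2$. Now use the Cauchy--Schwarz inequality and \eqref{eq:CM}.
\end{proof}

We draw two consequences from \eqref{eq:main}. First, let $v$ be an adapted solution of the linearization and $|p|=1$. Then $\langle p,v_t\rangle$ is Gaussian given $\cF_a$, and
\begin{align}\label{eq:varlin}
\operatorname{Var}(\langle p,v_t\rangle\mid\cF_a)\ge c\int_{a-1}^{t-1}g(y_s)^2|v_s|^2\,\d s,
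\end{align}
where $c$ depends only on $H$ and $A$.

Second, consider a pair. Let $I_l=[a_l,t_l]$, $l\le L$, be intervals of length at most one with $-b\le a_1$ and $t_{l-1}\le a_l$. Let $|p_l|=1$ and $\cA\in\cF_{a_1}$. Conditioning successively on $\cF_{a_L},\dots,\cF_{a_1}$ and using \eqref{eq:ell}, we get for $K\ge1$
\begin{align}\label{eq:small}
\P\Big(\cA;\ \forall l:\ \sup_{I_l-1}(|y|\vee|\ty|)\le K,\ \|z\|_{L^2(I_l-1)}\ge\sigma,\ |\langle p_l,z_{t_l}\rangle|\le\eps\Big)\le\P(\cA)\Big(\frac{CK^q\eps}{\sigma}\Big)^L .
\end{align}

Let $x=(\bX,y)$, and let $E(x)$ be the closure of the $\gamma$-controlled paths on $J_0$ in the norm $\|\cdot\|_0$. These spaces form a measurable field \cite[Theorem 4.12]{GVR24}; the proof given there is pathwise. By Lemma \ref{lem:lin}, $\psi=\psi_0\colon E(x)\to E(\theta x)$ is a compact cocycle with $\log^+\|\psi\|\in L^1$. All norms involved are Borel functions of $x$. The Multiplicative Ergodic Theorem of \cite[Theorem 4.17]{GVRS22} and \cite[Theorem 1.21]{GVR23} therefore gives the following, almost surely.
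\begin{itemize}
\item There are constants $\lambda_1\ge\lambda_2\ge\dots$ in $[-\infty,\infty)$, tending to $-\infty$, with $j^{-1}\log D_k(\psi^j)\to\lambda_1+\dots+\lambda_k$. Here $D_k$ is the maximal expansion of $k$-dimensional volume.
\item Let $\chi_1>\chi_2>\dots$ be the distinct finite values, with multiplicities $m_i$. There are invariant splittings $E=H^1\oplus\dots\oplus H^i\oplus F_i$ with $\dim H^i=m_i$ and $F_i$ closed.
\item The cocycle is invertible on $H^i$, where nonzero vectors have forward growth rate $\chi_i$ and backward growth rate $-\chi_i$. Vectors in $F_i$ have forward growth rate at most $\chi_{i+1}$.
\end{itemize}
Let $U_i=H^1\oplus\dots\oplus H^i$, and let $\Pi_i$ be the projection onto $U_i$ along $F_i$. The constants attached to these spaces below are suprema over Borel families in Polish spaces. They are thus universally measurable, and we pass to Borel subsets of equal measure without comment.

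\begin{proposition}\label{prop:finite}
All Lyapunov exponents are finite. If $g\ge\sigma$ on $\R^n$, then $\lambda_1+\dots+\lambda_k\ge c_k\log\sigma-C_k$, where $c_k,C_k>0$ depend only on $k$, $H$ and $A$.
\end{proposition}

\begin{proof}
Fix a unit vector $p$. Let $v^1,\dots,v^k$ solve the linearization with $v^i_t=t^{i-1}p$ on $J_0$. Put $h=1/(2k)$ and $I_l(a)=[a+(2l-2)h,\,a+(2l-1)h]$, and let $a'=a+1+h$ for $a\ge-1$. For $0\le l\le k$, let $V_l$ be the integral of $\det(\langle p,v^i_{s_j}\rangle)_{i,j}^2$ over
\[
I_1(a')\times\dots\times I_l(a')\times I_{l+1}(a)\times\dots\times I_k(a).
\]
Write $V(a)=V_0$, so that $V(a')=V_k$ and $V(-1)>0$.

Condition on $\cF_{1+\inf I_l(a)}$. In the determinant defining $V_l$, all columns except the $l$-th are then known. So $V_l$ is the squared norm of a Gaussian vector in a Hilbert space. By \eqref{eq:varlin}, applied to the combinations of the $v^i$ given by the cofactors, its covariance has trace
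\[
\tau\ge c\,h\,V_{l-1}\inf_{I_l(a)}g(y)^2 .
\]
Such a squared norm is at least $\sum_i\tau_i(\xi_i+c_i)^2$, with standard normal $\xi_i$ and $\sum\tau_i=\tau$. By Jensen's inequality, the conditional mean of its logarithm is at least $\log\tau+\E\log\xi_1^2$. Hence
\[
\E\log V(a')\ge\E\log V(a)+2k\,\E\log\inf_{[a,a+1]}g(y)-C_k .
\]
By \eqref{eq:g}, the middle term is bounded below uniformly in $a$. On the other hand, $V(a)\lesssim D_k(\psi^j)^2(1+\|\psi_j\|)^{2k}$ for $j=\lfloor a\rfloor+1$. By Fatou's lemma, $\limsup a^{-1}\E\log V(a)\le2(\lambda_1+\dots+\lambda_k)$. Iterating $a\mapsto a'$ proves both claims.
\end{proof}

Thus $D$ in \eqref{eq:KY} is well defined. For $m\ge1$, we have $D>m$ if $\lambda_1+\dots+\lambda_m>0$, and $D<m$ if this sum is negative.

\begin{lemma}\label{lem:norms}
Let $0<4\eta<\chi_i-\chi_{i+1}$, and define
\[
|v|^+=\sup_{\ell\ge0}e^{\ell(\chi_i-\eta)}\|\psi^{-\ell}\Pi_iv\|,\qquad |v|^-=\sup_{\ell\ge0}e^{-\ell(\chi_{i+1}+\eta)}\|\psi^\ell(1-\Pi_i)v\| .
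\]
Then $\|v\|\le|v|^++|v|^-\le C_i(x)\|v\|$, where $\log C_i(\theta^jx)=o(|j|)$ as $j\to\pm\infty$.

Moreover, for every $\epsilon>0$ there is $\epsilon'>0$ with the following property. Suppose that $|\hat v-\psi v|^\pm\le\epsilon'(|v|^++|v|^-)$, and let $\mathcal C_i=\{|v|^-\le\epsilon|v|^+\}$.
\begin{itemize}
\item[(i)] If $v\in\mathcal C_i$, then $\hat v\in\mathcal C_i$ and $|\hat v|^+\ge e^{\chi_i-2\eta}|v|^+$.
\item[(ii)] If $v\notin\mathcal C_i$, then $|\hat v|^-\le e^{\chi_{i+1}+2\eta}|v|^-$.
\end{itemize}
\end{lemma}

\begin{proof}
Both seminorms are bounded, the first because $\dim U_i<\infty$ and the second by the uniform boundedness principle. By definition,
\[
|\psi v|^+\ge e^{\chi_i-\eta}|v|^+,\qquad |v|^-=\max\big\{\|(1-\Pi_i)v\|,\ e^{-\chi_{i+1}-\eta}|\psi v|^-\big\}.
\]
This gives (i) and (ii). Let $C_i$ be one plus the sum of the operator norms of the two seminorms. The same relations give $C_i\lesssim(1+\|\psi\|)\,C_i\circ\theta$. So $\log C_i-\log C_i\circ\theta$ has an integrable positive part. Its Birkhoff averages converge almost surely in both time directions. They telescope and hence tend to zero in probability, so the limit is zero.
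\end{proof}

\begin{lemma}\label{lem:ucp}
Let $I\subset J_0$ be an interval. Almost surely, no nonzero element of $U_i$ vanishes on $I$.
\end{lemma}

\begin{proof}
For fixed $s$, the sequence $2^{kH}B_{s,s+2^{-k}}$ is stationary and Gaussian with correlations tending to zero. It is therefore almost surely dense in $\R^d$. Since $2\beta>H$, it follows that almost surely every controlled path that vanishes on an interval has derivative zero there.

Identify $v\in U_i$ with the complete solution of the linearization through it. If $v=0$ on an interval $I'$, then $DG(y)v=0$ on $I'-1$, so $v=0$ on $I'-1$ by \eqref{eq:g}. In particular, if $v$ vanishes on an interval of length one, then $v=0$.

Let $V(x)=\{v\in U_i(x):v=0\text{ on }I\}$. We have just seen that $V(\theta x)\subset\psi V(x)$. The dimensions of $V(x)$ and $V(\theta x)$ have the same law, so equality holds. Thus every $v\in V$ vanishes on $I+j$ for all $j$.

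Fix $\chi\in(\chi_{i+1}+\eta,\chi_i-\eta)$. By Lemma \ref{lem:norms}, $U_i$ consists exactly of the solutions on $(-\infty,0]$ with $\sup_\ell e^{\ell\chi}\|v\|_{-\ell}<\infty$. So $V$ depends only on the past. On $\{V\ne0\}$ we may therefore select an $\cF_0$-measurable $v\in V\setminus\{0\}$. For $t\in I+2$, \eqref{eq:varlin} shows that $v_t\ne0$ almost surely on this event. Hence $V=0$ almost surely.
\end{proof}

\section{The upper bound for the dimension}\label{sec:upper}

We adapt the covering argument of \cite{Led81,Thi87}. Return times compensate for the lack of compactness.

\begin{proposition}\label{prop:upper}
Let $\eta>0$. For almost every $\omega$, there are $\mu_\omega$-large sets whose upper box dimension for $\|\cdot\|_0$ is less than $D+\eta$.
\end{proposition}

\begin{proof}
It suffices to prove this with $C\eta$ in place of $\eta$, for small $\eta$. Let $\alpha=-\lambda_{m_*+1}=-\chi_p$, so that $\sum_{i\le p}m_i(\chi_i+\alpha)=\alpha D$. Decompose vectors along $H^1,\dots,H^p,F_p$. This shows that, for almost every $x$ and all large $\ell$, the image of the unit ball under $\psi^\ell$ is covered by $e^{\ell(\alpha D+\eta)}$ balls of radius $e^{-\alpha\ell}/8$.

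Choose $\ell_0$ and a set $\Gamma_0$ of positive measure on which this holds for all $\ell\ge\ell_0$, and on which $\cN_0\le\ell_0$. We take $\ell_0$ so large that $\{0,\dots,k\}$ has at most $Ce^{\eta k}$ subsets with gaps at least $\ell_0$.

For $x\in\Gamma_0$, let $j_0=0$ and let $j_{l+1}$ be the first $j\ge j_l+\ell_0$ with $\theta^jx\in\Gamma_0$. By Birkhoff's theorem, there are $\Gamma_1\subset\Gamma_0$ of positive measure and a constant $C_1$ such that on $\Gamma_1$
\[
\sum_{j_l<j\le j_{l+1}}\log\cN_j\le\eta j_l+C_1\qquad\text{for all }l .
\]
In particular, $j_{l+1}-j_l\le2(\eta j_l+C_1)$.

Fix $\omega$. Consider two solutions in $\Gamma_1$ with the same return times $j_l,j_{l+1}$, and put $\ell=j_{l+1}-j_l$. Iterating \eqref{eq:lip} and \eqref{eq:taylor} gives
\[
\|z^{(j_{l+1})}-\psi^\ell z^{(j_l)}\|\le e^{c(\eta j_l+C_1)}\|z\|_{j_l}^2 .
\]
Let $\rho_j=\rho_0e^{-\alpha j}$. If $\eta$ and $\rho_0$ are small and $\|z\|_{j_l}\le\rho_{j_l}$, the right-hand side is at most $\rho_{j_{l+1}}/8$. So a set of such solutions with diameter at most $\rho_{j_l}$ at time $j_l$ splits into $e^{\ell(\alpha D+\eta)}$ sets of diameter at most $\rho_{j_{l+1}}$ at time $j_{l+1}$.

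At time $0$, the fibre of $\Gamma_1$ is covered by a bounded number of sets of diameter $\rho_0$. We subdivide up to the last return before $k$, use \eqref{eq:lip} from there to $k$, and sum over the possible return times. It follows that the fibres of $\theta^k\Gamma_1$ are covered by $Ce^{k(\alpha D+2\eta)}$ sets of $\|\cdot\|_0$-diameter at most $Ce^{-k(\alpha-c\eta)}$.

By ergodicity, almost every $x$ lies in $\bigcup_{k\le k'\le(1+\eta)k}\theta^{k'}\Gamma_1$ for all large $k$. The sets on which this holds for all $k\ge k_1$ are the required large sets.
\end{proof}

\section{The two-point motion}\label{sec:two}

All constants in this section are independent of the pair.

\subsection{Differences do not collapse}

\begin{proposition}\label{prop:nc}
Let $\Lambda,\eta>0$. There is $L\in\N$ such that the following holds for every integer $L'>L$, every sufficiently small $\eta_0>0$, all large $N$ and all $j\ge-b$. Put $\rho=e^{-\eta N}$ and $\delta=e^{-\eta_0N}$. The probability that $y$ and $\ty$ have $C^\gamma$-norm at most $N^3$ on $[j-1,j+L']$ and that
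\[
\sup_{J_j}|z|\ge\delta,\qquad \Leb\{t\in[j+L,j+L']:|z_t|<\rho\}>\delta
\]
is at most $e^{-\Lambda N}$.
\end{proposition}

\begin{proof}
All events are intersected with the bound on the $C^\gamma$-norms.

\textbf{Step 1.} Let $\sigma=e^{-\eta'N}$ for a fixed $\eta'>0$, and let $I$ be an interval with $\sigma\le|I|\le1$. We claim that the event
\[
\sup_I|z|\ge\sigma,\qquad \sup_{I+1}|z|\le\sigma^{10}
\]
has probability smaller than any exponential in $N$. Divide $I$ into intervals of length between $\sigma^4$ and $2\sigma^4$. Since $4\gamma>1$, we have $|z|\ge\sigma/2$ on one of them. Cut that interval into $L_1$ equal parts. On each part the $L^2$-norm of $z$ is at least $\sigma^4$. By \eqref{eq:small} and a union bound, the probability is at most $\sigma^{-4}(N^c\sigma^6)^{L_1}$. Since $L_1$ is arbitrary, the claim follows.

\textbf{Step 2.} Choose $L_2$ with $\eta L_2/2>\Lambda+2$, and let $L=2L_2+1$. Divide $J_j$ into intervals of length between $\delta^2$ and $2\delta^2$. On one of them, say $I_*$, we have $\sup|z|\ge\delta$. By Step 1 we may assume that $\|z\|_{L^2(I_*+i)}\ge\delta^{C_L}$ for $0\le i\le L$, where $C_L=8\cdot10^L$.

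Take $t_l\in J_{j+2l+1}\setminus(I_*+\Z)$ for $l=1,\dots,L_2$. Each interval $[t_l-2,t_l-1]$ contains one of these translates of $I_*$. By \eqref{eq:small}, the probability that $|z_{t_l}|<\rho^{1/2}$ for all $l$ is at most $(N^c\rho^{1/2}\delta^{-C_L})^{L_2}$.

Now integrate over the $t_l$, apply Markov's inequality, and sum over $I_*$. The probability that $\{|z|<\rho^{1/2}\}$ has measure greater than $3\delta^2$ in each of these $L_2$ windows is at most
\[
\delta^{-2-2L_2}\big(N^c\rho^{1/2}\delta^{-C_L}\big)^{L_2}\le e^{-(\Lambda+1)N}
\]
for small $\eta_0$. So we may assume that $\Leb\{t\in J_i:|z_t|<\rho^{1/2}\}\le3\delta^2$ for some $i\le j+L$.

\textbf{Step 3.} Suppose that $\Leb\{t\in J_i:|z_t|<\rho'\}\le\delta'$, where $\delta^2\le\delta'\le\delta$. Take $t_1<\dots<t_{L_3}$ in $J_{i+1}$, at distance at least $2\delta'$ from each other and from $i$. Then $z$ has $L^2$-norm at least $\rho'\delta$ on each $[t_l-2\delta',t_l]-1$. By \eqref{eq:small}, the probability that $|z_{t_l}|<\rho'\delta^4$ for all $l$ is at most $(N^c\delta^3)^{L_3}$.

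A subset of $J_{i+1}$ of measure greater than $(4L_3+3)\delta'$ contains a set of such tuples of measure at least $\delta^{2L_3}/L_3!$. Hence
\[
\Leb\{t\in J_{i+1}:|z_t|<\rho'\delta^4\}\le(4L_3+3)\delta'
\]
outside an event of probability $L_3!\,(N^c\delta)^{L_3}$. This is at most $e^{-(\Lambda+1)N}$ if $L_3$ is large in terms of $\eta_0$.

We apply this at most $L'$ times, starting from Step 2. The threshold stays above $\rho^{1/2}\delta^{4L'}$, which exceeds $\rho$ for small $\eta_0$. The exceptional times have total measure at most $C\delta^2\le\delta$.
\end{proof}

\subsection{Moving one solution and fixing the other}

\begin{lemma}\label{lem:control}
Consider \eqref{eq:lin} on $[0,3]$, with the bounds of Lemma \ref{lem:lin} and $w=0$ on $J_0$. Let $e$ solve the equation with $Z=0$ on $J_3$, and let $\|e\|_{\gamma,2},\|e\|_{\gamma,3}\le1$. For every $\sigma\in(0,1)$ there is a smooth $\zeta$ with $\zeta_0=0$ and $\|\zeta\|_{C^1}\lesssim(K/\sigma)^c$ such that $Z=\int\zeta$ yields $\|w-e\|_3\le\sigma$.
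\end{lemma}

\begin{proof}
Let $\alpha=(\beta+\gamma)/2$ and $1/\eps\in\N$. We first construct a continuous path $w$ with $w'_t=Q_{t-1}w_{t-1}$.

On $J_1$, put $w_t=te_1$. On $J_2$, let $\bar w$ continue this segment as a solution with $Z=0$. Let $w-\bar w$ be the piecewise linear interpolation of $e-\bar w$ with mesh $\eps$. Then $w_2=e_2$, and $\phi=Q(w-e)$ satisfies $\|\phi\|_{C^\alpha(J_2)}\lesssim K^c\eps^{\gamma-\alpha}$.

For $J_3$ we use the sewing lemma below exponent one \cite[Theorems 2.2 and 3.2]{BZ22}. It states that if $\Xi$ is continuous and $|\Xi_{s,t}-\Xi_{s,u}-\Xi_{u,t}|\le M|t-s|^a$ with $0<a<1$, then some path $Y$ satisfies $|Y_{s,t}-\Xi_{s,t}|\le C_aM|t-s|^a$. Apply it to $\Xi_{s,t}=\phi_{s-1}X_{s,t}$ with $a=\alpha+\gamma$. We obtain $Y$ with
\[
Y_2=0,\qquad Y'=\phi_{\cdot-1},\qquad \|Y\|_{\alpha,3}\lesssim K^c\eps^{\gamma-\alpha}.
\]
Put $w=e+Y$ on $J_3$.

Now define $Z$ by \eqref{eq:lin}. Its Gubinelli derivative vanishes, so $[Z]_{2\alpha}\lesssim K^c/\eps$. Choose $\eps$ so that $\|Y\|_3\le\sigma/2$. Extend $Z$ by a constant to the left of $0$, and replace it by its one-sided mollification at scale $\eps'$. This changes $Z$ by at most $C[Z]_{2\alpha}(\eps')^{2\alpha-2\beta}$ in $[\,\cdot\,]_{2\beta}$. By Lemma \ref{lem:lin}(i), it suffices to take for $\eps'$ a small multiple of a power of $\sigma/K$.
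\end{proof}

Fix $\rho\in(0,1)$, an integer $j_0\ge3-b$, and a continuous $\zeta\colon[j_0-3,j_0]\to\R^n$, extended by zero. Let $\ty^\zeta$ agree with $\ty$ up to time $j_0-3$ and then solve \eqref{eq:main} with the additional drift $\kappa^\zeta_t\zeta_t$. Here
\[
\kappa^\zeta_t=\min\big\{1,\big(2|\ty^\zeta_{t-1}-y_{t-1}|/\rho-1\big)^+\big\},\qquad\text{and we put}\qquad u^\zeta_t=\kappa^\zeta_t\,R(y_{t-1},\ty^\zeta_{t-1})\,\zeta_t .
\]
By \eqref{eq:R}, both $y$ and $\ty^\zeta$ solve the original equation driven by $T_{u^\zeta}\bB$.

\begin{lemma}\label{lem:kick}
Let $\cA$ be a Borel set of triples $(\bX,y,\ty)$ on which $|y|,|\ty|\le K$ on $[j_0-4,j_0]$, where $K\ge1$. Suppose that $K^q\|\zeta\|_\infty/\rho$ is below a small constant. Then for every $\eta\in(0,1)$,
\[
\P\big((\bB,y,\ty)\in\cA\big)\le C_\eta\,\P\big((T_{u^\zeta}\bB,y,\ty^\zeta)\in\cA\big)^{1-\eta}.
\]
\end{lemma}

\begin{proof}
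The process $\cK u^\zeta$ is adapted. Let $\tau$ be the first time at which $\int_{-\infty}^\tau|\cK u^\zeta|^2=1$. Add to $W$ the drift $\cK u^\zeta$ stopped at $\tau$. Let $\mathcal T$ consist of the lift of the resulting fBm and the two solutions that it drives from time $j_0-3$ on.

By Girsanov's theorem, $\mathcal T$ has the law of $(\bB,y,\ty)$ under a measure whose density is bounded in $L^{1/\eta}$ by some $C_\eta$. H\"older's inequality gives $\P((\bB,y,\ty)\in\cA)\le C_\eta\P(\mathcal T\in\cA)^{1-\eta}$.

Up to time $\tau$, the triple $\mathcal T$ equals $(T_{u^\zeta}\bB,y,\ty^\zeta)$, by causality. If $\mathcal T\in\cA$, then $|u^\zeta|\lesssim K^q\|\zeta\|_\infty/\rho$ up to time $\tau$. By \eqref{eq:CM} this forces $\tau=\infty$.
\end{proof}

\subsection{The probability of a close approach}
Fix an interval $I\subset J_0$, integers $T\ge0$ and $p\ge1$, and a small $\eta>0$. Put $M=\dim U_p$. A Borel set $\Gamma$ of points $x=(\bX,y)$ is called \emph{regular} if the conclusions of Section \ref{sec:spectrum} hold along its orbits and, for some $K_0$ and uniformly on $\Gamma$,
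\[
\cN_j\le K_0(1+|j|),\qquad \max_{i\le p}\log C_i(\theta^jx)\le K_0+o(|j|),\qquad \|v\|_0\le K_0\|v\|_{L^2(I)}\ \text{ on }U_p(x).
\]
By Lemmas \ref{lem:norms} and \ref{lem:ucp} and Egorov's theorem, there are regular sets of probability arbitrarily close to one. We are free to enlarge $K_0$. Let $\cG$ be the event that $(\bB,y)\in\Gamma$ and $\cN_j(\bB,\ty)\le K_0(1+|j|)$ for all $j$.

Given $k_0$, $\eta_0$ and $s$, the \emph{separation index} of a pair is the smallest $k\ge k_0$ with
\[
\sup_{J_{-k}}|z|>e^{-\eta_0(k+s)} .
\]
Let $\cG_k$ be the part of $\cG$ on which this index equals $k$.

\begin{proposition}\label{prop:key}
For every $\Lambda>0$ there are $k_0$ and $\eta_0>0$ with the following property. Let $\Gamma$ be regular, let $s$ be large (depending on $\Gamma$ and $K_0$), let $k_0\le k\le b$, and put $N=k+s$.
\begin{itemize}
\item[(i)] For $0<\eps\le e^{-s}$,
\[
\P\big(\cG_k,\ \|z\|_{L^2(I)}\le\eps\big)\le e^{-\Lambda N}+e^{C\eta N}\prod_{l\le M}\min\{1,\eps e^{-k\lambda_l}\}^{1-\eta}.
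\]
If $k\le k_0+1$, the second term can be omitted.
\item[(ii)] If $k\ge k_0+2$, then on $\cG_k$ either $\|z\|_{-T}\le C_\Gamma\|z\|_{L^2(I)}$ or $\|z\|_{L^2(I)}\le e^{k\chi_{p+1}+C\eta N}$.
\end{itemize}
The constant $C$ depends only on $M$.
\end{proposition}

\begin{proof}
Take $L$ from Proposition \ref{prop:nc}, and put $k_0=L+T+6$ and $L'=k_0+1$. Let $\eta_0\le\eta$ be small, $\rho=e^{-\eta N}$ and $\delta=e^{-\eta_0N}$. Outside an event of probability $e^{-\Lambda N}$, we have on $\cG_k$
\begin{align}\label{eq:spread}
\Leb\{t\in[-k+L,-k+L']:|z_t|<\rho\}\le\delta .
\end{align}
If $k\le k_0+1$, this interval contains $I$, so \eqref{eq:spread} gives $\|z\|_{L^2(I)}>e^{-s}$. From now on let $k\ge k_0+2$. All terms $o(\cdot)$ are uniform on $\cG_k$.

\textbf{Step 1: cones.} By the minimality of $k$ and by \eqref{eq:lip},
\begin{align}\label{eq:close}
\|z\|_j\le e^{-\vartheta\eta_0(|j|+s)+o(|j|+s)}\qquad\text{for }-k+2\le j\le0 .
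\end{align}
Choose the aperture $\epsilon$ in Lemma \ref{lem:norms} small in terms of $\Gamma$. Then at time $0$, every $v\in\mathcal C_i$ with $i\le p$ satisfies
\begin{align}\label{eq:obs}
|v|^+\le C_\Gamma\|v\|_{L^2(I)} .
\end{align}
Let $w$ be the difference of two solutions whose distances from $y$ obey \eqref{eq:close}. By \eqref{eq:taylor}, Lemma \ref{lem:norms} applies to $v=w^{(j)}$ and $\hat v=w^{(j+1)}$ for $-k+2\le j<0$, once $s$ is large.

Take $w=z$. If $z^{(-T)}\in\mathcal C_p$, then Lemma \ref{lem:norms}(i) and \eqref{eq:obs} give the first alternative in (ii). Otherwise $z^{(j)}\notin\mathcal C_p$ for all $-k+2\le j\le-T$. Then Lemma \ref{lem:norms}(ii) and \eqref{eq:lip} give the second alternative.

\textbf{Step 2: a random perturbation.} Let $\cA$ be the set of triples in $\cG_k$ that satisfy \eqref{eq:spread} and $\|z\|_{L^2(I)}\le\eps$. Put $j_0=-k+L+4$. Let $\nu$ be the law of $\rho^4$ times a standard Brownian motion on $[j_0-3,j_0]$. For large $N$, the set $\{\|\zeta\|_\infty\le\rho^3\}$ has $\nu$-measure at least $\frac12$, and Lemma \ref{lem:kick} applies to its elements. Averaging over $\zeta$ gives
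\begin{align}\label{eq:avg}
\P(\cA)^{1/(1-\eta)}\le C_\eta\,\E\,\nu(\cZ),\qquad \cZ=\big\{\zeta:\|\zeta\|_\infty\le\rho^3,\ (T_{u^\zeta}\bB,y,\ty^\zeta)\in\cA\big\}.
\end{align}
We bound $\nu(\cZ)$ for each realization with $\cZ\neq\emptyset$. For $\zeta\in\cZ$ we have $|u^\zeta|\le\rho$, so the corresponding controlled norms agree up to a factor of $3$. Fix $\zeta^0\in\cZ$ and put $\bX=T_{u^{\zeta^0}}\bB$. From now on we use the cocycle and the splitting of the point $(\bX,y)\in\Gamma$.

\textbf{Step 3: the response.} For $\zeta\in\cZ$, the path $\ty^\zeta$ solves the equation driven by $\bX$ with the additional drift $\kappa^\zeta\zeta-G(\ty^\zeta_{\cdot-1})u^{\zeta^0}$. Let $\zeta,\zeta'\in\cZ$ and $w=\ty^\zeta-\ty^{\zeta'}$. The terms
\[
(\kappa^\zeta-\kappa^{\zeta'})\zeta'\qquad\text{and}\qquad\big(G(\ty^\zeta_{\cdot-1})-G(\ty^{\zeta'}_{\cdot-1})\big)u^{\zeta^0}
\]
are bounded by $C\rho|w_{\cdot-1}|$, and we absorb them into $P$. Thus $w$ vanishes before time $j_0-3$, and on $[j_0-3,j_0]$ it solves \eqref{eq:lin} with $Z=\int\kappa^\zeta(\zeta-\zeta')$. By \eqref{eq:close}, its coefficients are within $\delta^\vartheta e^{o(N)}$ of $(Df(y),DG(y))$.

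By \eqref{eq:spread}, $\kappa^\zeta=1$ outside a set of measure $\delta$. So replacing $\kappa^\zeta$ by $1$ changes $Z$ by at most $\delta^{1-2\beta}\|\zeta-\zeta'\|_\infty$ in $[\,\cdot\,]_{2\beta}$. Lemma \ref{lem:lin} now shows that $w^{(j_0)}$ equals the response of the linearization to the forcing $\int(\zeta-\zeta')$, up to an error of at most
\[
\delta^{c_0}e^{o(N)}\|\zeta-\zeta'\|_\infty,\qquad c_0=\min\{\vartheta,1-2\beta\}.
\]

By John's theorem and the Gram--Schmidt procedure, there is a basis $e^1,\dots,e^M$ of $U_p$ at time $j_0$ that is adapted to the flag $U_1\subset\dots\subset U_p$ and satisfies $|a|\le\|\sum a_le^l\|\le\sqrt M|a|$. By Lemmas \ref{lem:norms} and \ref{lem:lin}(i), the backward continuations of the $e^l$ have $\gamma$-norms $e^{o(N)}$ on $J_{j_0-1}$ and $J_{j_0}$.

Apply Lemma \ref{lem:control} to each $e^l$, with accuracy $\delta^{c_1}$ for a small fixed $c_1>0$. We obtain smooth $\zeta^1,\dots,\zeta^M$, vanishing at $j_0-3$, with $\|\zeta^l\|_{C^1}\le\delta^{-c_0/2}$. If $\zeta,\zeta'\in\cZ$ and $\zeta-\zeta'=\sum a_l\zeta^l$, then
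\begin{align}\label{eq:resp}
\Big\|w^{(j_0)}-\sum a_le^l\Big\|\le\delta^{c_1}e^{o(N)}|a| .
\end{align}
In particular, the $\zeta^l$ are linearly independent.

\textbf{Step 4: the volume.} Suppose that $\sum a_le^l\in U_i$ in \eqref{eq:resp}. Then $w^{(j_0)}\in\mathcal C_i$ and $|w^{(j_0)}|^+\ge|a|/2$. After time $j_0$, both paths solve the equation driven by $\bX$. Since $\|w\|_{L^2(I)}\le2\eps$, Step 1 gives
\[
|a|\le r_i:=C'\eps e^{-k\chi_i+2\eta k},
\]
with $C'$ independent of $k$, $s$ and $\eps$.

Let $p'\le p$ be the largest index with $\eps e^{-k\chi_{p'}}<1$; if there is none, the claim is trivial. Put $M'=\dim U_{p'}$. For any $\bar\zeta$, consider the slice
\[
\Big\{a\in\R^{M'}:\bar\zeta+\sum a_l\zeta^l\in\cZ\Big\}\subset\R^{m_1}\times\dots\times\R^{m_{p'}} .
\]
Two of its points that agree in all blocks after the $i$-th are at distance at most $r_i$. Applying Fubini's theorem block by block, starting with the last one, we see that the slice has volume at most $\prod_{i\le p'}(2r_i)^{m_i}$.

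Each $\zeta^l$ has Cameron--Martin norm at most $\rho^{-5}$ for $\nu$. So the conditional density of $a$ under $\nu$, given the orthogonal component, is at most $\rho^{-5M'}$. Therefore $\nu(\cZ)\le\rho^{-5M}\prod_{i\le p'}(2r_i)^{m_i}$. Together with \eqref{eq:avg}, this proves (i).
\end{proof}

\begin{corollary}\label{cor:two}
Let $I\subset J_0$ be an interval, $T\ge0$ and $\eta',\Lambda'>0$. For each of the following two statements, the parameters above can be chosen so that it holds for every regular $\Gamma$ and all large $s$.
\begin{itemize}
\item[(i)] If $\lambda_1>0$, then
$\P\big(\bigcup_{k\le b}\cG_k,\ \|z\|_{L^2(I)}\le e^{-s}\big)\le e^{-(D-\eta')s}$.
\item[(ii)] We have
$\P\big(\bigcup_{k\le b}\cG_k,\ \|z\|_{L^2(I)}\le e^{-s},\ \|z\|_{-T}>C_\Gamma e^{-s}\big)\le e^{-\Lambda's}$.
\end{itemize}
\end{corollary}

\begin{proof}
(i) Take $p$ with $\chi_p=\lambda_{m_*+1}$, and take $\Lambda=D+1$. By \eqref{eq:KY},
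\[
\sum_{l\le M}(s+k\lambda_l)^+\ge\sum_{l\le m_*}(s+k\lambda_l)+(D-m_*)(s+k\lambda_{m_*+1})=sD .
\]
The left-hand side is also at least $k\lambda_1$. Now sum Proposition \ref{prop:key}(i) over $k$, with $\eta$ small.

(ii) Take $\Lambda=\Lambda'+1$ and an integer $M'\ge8(\Lambda+1)$. Choose $p$ with $M\ge M'$ and $\chi_{p+1}\le\min\{-1,2\lambda_{M'}\}$. For $k\ge k_0+2$, Proposition \ref{prop:key}(ii) allows us to apply part (i) of that proposition with
\[
\eps=\min\{e^{-s},e^{k\chi_{p+1}+C\eta N}\}\le e^{-s'+C\eta N},\qquad s'=\max\{s,k|\chi_{p+1}|\}\ge N/2 .
\]
For $l\le M'$ we have $s'+k\lambda_l\ge s'/2\ge N/4$. So for small $\eta$, the $k$-th term has probability at most $2e^{-\Lambda N}$. This also holds for $k\le k_0+1$. Summing over $k$ proves the claim.
\end{proof}

\section{Dimension, embedding, and finite-dimensional reduction}\label{sec:main}

\begin{theorem}[Dimension and equivalence of distances]\label{thm:dim}
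Assume that $\lambda_1\ne0$. For almost every $\omega$ and every compact interval $I$, the following holds.
\begin{itemize}
\item[(i)] The measure $\mu_\omega$ has dimension $D$ for each of the distances $\|z\|_0$, $\sup_I|z|$ and $\|z\|_{L^2(I)}$.
\item[(ii)] If $I\subset[-1,\infty)$, these three distances are bi-Lipschitz equivalent on large sets.
\end{itemize}
\end{theorem}

\begin{proof}
By shift invariance and monotonicity, we may fix $I\subset[-1,\infty)$ with rational endpoints. By \eqref{eq:lip}, on large sets
\[
\|z\|_{L^2(I)}\lesssim\sup_I|z|\lesssim\|z\|_0 .
\]
So the upper bounds in (i) follow from Proposition \ref{prop:upper} and Lemma \ref{lem:dim}(i). For the remaining claims, we may shrink $I$ so that it lies in one window.

The independent pair is stationary. By Poincar\'e recurrence, its separation index is almost surely finite on $\{y\ne\ty\}$. For $\lambda_1<0$ we have $D=0$, and (i) is already proved. So in Steps 1 and 2 let $\lambda_1>0$, and shift time so that $I\subset J_0$.

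\textbf{Step 1: there are no atoms.} Start from the independent pair. For $a\in\R^d$ and $b\in\N$, put $u^b=a\mathbf 1_{J_{-b}}$. Let $\ty^b$ continue $\ty|_{(-\infty,-b-1]}$ as a solution driven by $T_{u^b}\bB$. Then $(y,\ty^b)$ is a pair.

If two values $a,a'$ both give $\ty^b=y$ on $J_{-b}$, then $G(\ty_{t-1})(a-a')=0$ on $J_{-b}$. Since $G$ never vanishes, such values lie in a proper affine subspace. By Fubini's theorem we can fix $a$ such that $\sup_{J_{-b}}|\ty^b-y|>0$ almost surely. The law of this supremum does not depend on $b$. Hence, for fixed $s$, the separation index of $(y,\ty^b)$ is at most $b$ with probability tending to one as $b\to\infty$.

Given $\omega$, the path $\ty^b$ is independent of $y$ and has law $\mu_{\omega+h_b}$, where $h_b=\int\cK u^b$. The functions $\cK u^b$ are translates of one element of $L^2$. So they converge weakly to zero, and the Cameron--Martin densities of the shifts $h_b$ are bounded in $L^2$. This has two consequences.
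\begin{itemize}
\item The probability of $\cG$ for $(y,\ty^b)$ can be made close to one, uniformly in $b$, by the choice of $\Gamma$ and $K_0$.
\item We have $\Psi(\omega+h_b)\to\Psi(\omega)$ in probability for every bounded measurable $\Psi$. This is clear for continuous functions of finitely many Wiener integrals, and it extends by density. Therefore $(y,\ty^b)\to(y,\ty)$ in law.
\end{itemize}
By the portmanteau theorem and Corollary \ref{cor:two}(i),
\[
\P(y=\ty)\le\liminf_{b\to\infty}\P\big(\|\ty^b-y\|_{L^2(I)}<e^{-s}\big)\le\sup_b\P(\cG^c)+e^{-(D-\eta')s}.
\]
Since $D\ge1$, the right-hand side is arbitrarily small. So $y\ne\ty$ almost surely.

\textbf{Step 2: the lower bound.} Let $\Gamma_\omega$ be the fibre of a regular set. By Step 1 and Corollary \ref{cor:two}(i),
\[
\E\int_{\Gamma_\omega}\mu_\omega\big\{\ty\in\Gamma_\omega:\|z\|_{L^2(I)}\le e^{-s}\big\}\,\mu_\omega(\d y)\le e^{-(D-\eta')s}.
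\]
By Markov's inequality and the Borel--Cantelli lemma, the integrand is at most $e^{-(D-2\eta')s}$ for almost every $y\in\Gamma_\omega$ and all large integers $s$. Lemma \ref{lem:dim}(ii) now gives the lower bound for $L^2(I)$. It follows for the other two distances as well.

\textbf{Step 3: proof of (ii).} Let $I\subset J_T$. We use Corollary \ref{cor:two}(ii), shifted by $T$, with $\Lambda'=2D+3$. For almost every $\omega$ and all large integers $s$, the set
\[
\mathcal E_s=\big\{(y,\ty)\in\Gamma_\omega^2:\|z\|_{L^2(I)}\le e^{-s},\ \|z\|_0>C_\Gamma e^{-s}\big\}
\]
has $\mu_\omega\otimes\mu_\omega$-measure at most $e^{-(2D+2)s}$.

By Proposition \ref{prop:upper} and Lemma \ref{lem:dim}(i), almost all of $\Gamma_\omega$ is exhausted by sets $S$ such that
\[
\mu_\omega(\Gamma_\omega\cap B(y,\eps))\ge\eps^{D+1/2}\qquad\text{for }y\in S,\ \eps\le\eps_0(S).
\]
Here and below, balls refer to $\|\cdot\|_0$. Suppose that $y,\ty\in S$ satisfy $\|z\|_{L^2(I)}\le e^{-s}/2$ and $\|z\|_0\ge2C_\Gamma e^{-s}$. By \eqref{eq:lip}, $\mathcal E_s$ then contains the product of the two balls of radius $ce^{-s}$ in $\Gamma_\omega$ around $y$ and $\ty$. This product has measure at least $(ce^{-s})^{2D+1}$, which is impossible for large $s$.

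So there is no such pair once $s\ge s_1(\omega,S)$. Since $\|z\|_0$ is bounded on $S$, we conclude that $\|z\|_0\lesssim\|z\|_{L^2(I)}$ for all $y,\ty\in S$.
\end{proof}

We can now prove the main result.

\begin{theorem}[Sharp embedding theorem]\label{thm:main}
Let Assumption \ref{ass} hold, and consider a stationary solution with $\lambda_1\neq0$. Fix any sampling map \eqref{eq:pi}. For almost every $\omega$, the following holds.
\begin{itemize}
\item[(i)] Let $\lambda_1+\dots+\lambda_m<0$. Then $\pi$ is injective on a subset of $C(\R,\R^n)$ of full $\mu_\omega$-measure. For every $\alpha\in(0,1)$ and every compact interval $I$, there are large sets $S$ such that
\[
\sup_I|\ty-y|\le C_S\,|\pi(\ty)-\pi(y)|^\alpha\qquad\text{for all }y,\ty\in S .
\]
The measure $\pi_*\mu_\omega$ has dimension $D<m$.
\item[(ii)] Let $\lambda_1+\dots+\lambda_m>0$. Then $\pi_*\mu_\omega$ is absolutely continuous on $\R^m$. For $\pi_*\mu_\omega$-almost every $\xi$, the conditional measure $\mu_\omega^\xi$ on $\pi^{-1}(\xi)$ has dimension $D-m>0$ for the supremum norm on any compact interval. In particular, $\pi$ is not injective on any set of positive measure.
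\end{itemize}
\end{theorem}

\begin{proof}
Fix a compact interval $I$. After a shift, we may assume that $t_1\ge1$ and $I\subset[-1,\infty)$. Put $t_0=t_1-1$ and $I_l=[\max\{t_{l-1},t_l-1\},t_l]$. Let $\eta>0$ be small. For the independent pair, let $\cP_K$ be the event that
\begin{itemize}
\item[(a)] $\mu_\omega(B(y,\delta))\le K\delta^{D-\eta}$ for all $\delta\le1$;
\item[(b)] $|y|,|\ty|\le K$ on $[-1,t_m]$;
\item[(c)] $\|z\|_0\le K\|z\|_{L^2(I_l-1)}$ for all $l$.
\end{itemize}
By Theorem \ref{thm:dim} and Proposition \ref{prop:upper}, for almost every $\omega$ there are large sets $S$ with the following properties. We have $S\times S\subset\cP_K$ for some $K\in\N$. The set $S$ is bounded and has upper box dimension less than $D+\eta$. On $S$, the map $\pi$ is Lipschitz, and $\sup_I|z|$ is equivalent to $\|z\|_0$.

The event that (a) holds and $\|z\|_0\le2\delta$ belongs to $\cF_0$, and its probability is at most $C_K\min\{1,\delta\}^{D-\eta}$. Therefore \eqref{eq:small} gives
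\begin{align}\label{eq:shell}
\P\big(\cP_K,\ \delta<\|z\|_0\le2\delta,\ |\pi(z)|\le\eps\big)\le C_K\min\{1,\delta\}^{D-\eta}\,(\eps/\delta)^m .
\end{align}
In what follows, $\delta$ and $\eps$ range over powers of two.

\textbf{Step 1: proof of (i).} Here $m>D$. Let
\[
\mathfrak m(\delta,\eps)=\mu_\omega\big\{\ty:(y,\ty)\in\cP_K,\ \|z\|_0>\delta,\ |\pi(z)|\le\eps\big\}.
\]
Summing \eqref{eq:shell} gives $\E\,\mathfrak m(\delta,\eps)\le C_K\eps^m\delta^{D-\eta-m}$ for $\delta\le1$. If $\eta$ is so small that $(m-D-2\eta)/\alpha>m-D+\eta$, then
\[
\sum_{\delta\le1}\ \sum_{\eps\le\delta^{1/\alpha}}\eps^{-D-2\eta}\,\E\,\mathfrak m(\delta,\eps)<\infty .
\]
So for almost every $(\omega,y)$ and every $K$, we have $\mathfrak m(\delta,\eps)\le\eps^{D+2\eta}$ whenever $\eps\le\delta^{1/\alpha}$ and $\eps$ is small enough.

By Lemma \ref{lem:dim}(i), after removing an arbitrarily small part of $S$ we obtain $S'\subset S$ and $\eps_0>0$ with the following property. For all $y\in S'$ and $\eps\le\eps_0$, the above bound holds and $\mu_\omega(S\cap B(y,\eps))\ge\eps^{D+\eta}$.

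Suppose that $y,\ty\in S'$ satisfy $\|z\|_0\ge2\delta$ and $|\pi(z)|\le\eps/2$, where $\eps\le\min\{\eps_0,\delta^{1/\alpha}\}$. Then all of $S\cap B(\ty,c\eps)$ is counted by $\mathfrak m(\delta,\eps)$. Hence $(c\eps)^{D+\eta}\le\eps^{D+2\eta}$, which is false for small $\eps$. It follows that $|\pi(z)|\gtrsim\|z\|_0^{1/\alpha}$ on $S'$. This is the H\"older estimate.

Now take $I=[-T,T]$ and corresponding sets $S_T$ of measure greater than $1-2^{-T}$. Then $\pi$ is injective on $\liminf_TS_T$, which has full measure.

Finally, on $S'$ the map $\pi$ is Lipschitz and has an $\alpha$-H\"older inverse. So $\pi(S')$ has upper box dimension less than $D+\eta$, and $\pi_*(\mu_\omega|_{S'})$ gives mass at most $C\eps^{\alpha(D-\eta)}$ to small balls centred in $\pi(S')$. We apply Lemma \ref{lem:dim}(i) and the differentiation theorem for measures on $\R^m$, and let $\alpha\to1$ and $\eta\to0$. This shows that $\pi_*\mu_\omega$ has dimension $D$.

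\textbf{Step 2: absolute continuity.} Now let $m<D-2\eta$. By (a), the event $\cP_K\cap\{\|z\|_0=0\}$ is null. For $\delta\in(0,\infty]$ put
\[
\mathfrak l(\delta)=\liminf_{\eps\to0}\ \eps^{-m}\mu_\omega\big\{\ty:(y,\ty)\in\cP_K,\ \|z\|_0\le\delta,\ |\pi(z)|\le\eps\big\}.
\]
By \eqref{eq:shell} and Fatou's lemma, $\E\,\mathfrak l(\delta)\le C_K\min\{1,\delta\}^{D-\eta-m}$. So almost surely $\mathfrak l(\infty)<\infty$, and $\mathfrak l(\delta)\le\delta^{D-m-2\eta}$ for all small $\delta$.

The first statement says that $\pi_*(\mu_\omega|_S)$ has finite lower density at almost every point for that measure. It is therefore absolutely continuous \cite[Theorem 2.12]{Mat95}. Since $S$ is large, $\pi_*\mu_\omega$ has a density $\varrho$.

\textbf{Step 3: the conditional measures.} For a Borel set $O$, the function $\xi\mapsto\varrho(\xi)\mu_\omega^\xi(O)$ is the density of $\pi_*(\mu_\omega|_O)$. Apply Lebesgue's differentiation theorem to the sets $O=S\cap O'$, where $O'$ runs through the balls with rational radii and centres in a countable dense set. Some such $O'$ lies between $B(y,\delta)$ and $B(y,2\delta)$. So for almost every $y\in S$ and small $\delta$,
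\[
\varrho(\pi(y))\,\mu_\omega^{\pi(y)}\big(S\cap B(y,\delta)\big)\lesssim\mathfrak l(2\delta)\lesssim\delta^{D-m-2\eta}.
\]
Moreover, $\varrho(\pi(y))>0$ for almost every $y$.

For the opposite bound, cover $S$ by $\delta^{-D-\eta}$ sets of diameter $\delta$. Let $n_\delta(\xi)$ be the number of these sets whose image under $\pi$ has $\xi$ in its closure. Then $\int n_\delta(\xi)\,\d\xi\lesssim\delta^{m-D-\eta}$. By the Borel--Cantelli lemma, $S\cap\pi^{-1}(\xi)$ has upper box dimension at most $D-m+2\eta$ for Lebesgue-almost every $\xi$. By Step 2, this holds for $\pi_*\mu_\omega$-almost every $\xi$.

Both bounds transfer to $\sup_I|z|$, which is equivalent to $\|z\|_0$ on $S$. Lemma \ref{lem:dim} and $\eta\to0$ show that $\mu_\omega^\xi$ has dimension $D-m$. In particular it has no atoms, which gives the last assertion.
\end{proof}

\begin{corollary}[Finite-dimensional reduction]\label{cor:reduction}
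In the setting of Theorem \ref{thm:main}, put $\xi_j=\pi(\theta^jy)\in\R^m$.
\begin{itemize}
\item[(i)] If $\lambda_1+\dots+\lambda_m<0$, there are measurable maps $\Psi$ and $F$ such that almost surely
\[
y=\Psi(\omega,\xi_0)\qquad\text{and}\qquad\xi_{j+1}=F(\theta^j\omega,\xi_j)\quad\text{for all }j\in\Z .
\]
The stationary solution is thus isomorphic to a random difference equation in $\R^m$.
\item[(ii)] If $\lambda_1+\dots+\lambda_m>0$, no such $F$ exists.
\end{itemize}
\end{corollary}

\begin{proof}
In case (i), the conditional law of $y$ given $(\omega,\xi_0)$ is a Dirac mass. This defines $\Psi$, and we take $F(\omega,\xi)=\pi(\theta\Psi(\omega,\xi))$.

In case (ii), suppose that $F$ exists. Then $(\omega,\xi_0)$ determines $\langle p_1,y_{t_1+j}\rangle$ for all $j\ge0$. By Theorem \ref{thm:main}(i), applied to more than $D$ of these samples, it determines $y$. This contradicts Theorem \ref{thm:main}(ii).
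\end{proof}

\begin{remark}
Ellipticity of $G$ alone would not suffice. Adjoin an uncoupled Ornstein--Uhlenbeck component to an equation with $\lambda_1>0$. Samples of that component are functions of the noise, so no number of them determines the solution.
\end{remark}

\section{Stationary solutions and examples}\label{sec:examples}

\begin{proposition}\label{prop:exist}
Suppose that all zeros of $\det(\lambda-A-e^{-\lambda}A_1)$ have negative real part. Then a stationary solution exists.
\end{proposition}

\begin{proof}
Let $y$ be the solution with $y=0$ on $(-\infty,0]$. Put $M_j=\sup_{J_j}|y|$, $n_j=1+\|\bB\|_j+\|\bB\|_{j-1}$, $\Theta_0=1$ and
\[
\Theta_j=\tfrac12\Theta_{j-1}+C_0\big(n_j^{1/\gamma}+M_j+M_{j-1}\big).
\]
By \eqref{eq:main} and \eqref{eq:sew}, these variables have moments of all orders. We claim that, if $C_0$ is large, then for $s,t\in J_j$ with $h:=\Theta_j|t-s|\le1$,
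\begin{align}\label{eq:local}
|y_{s,t}|\le h^\gamma,\qquad|y^\#_{s,t}|\le h^{2\gamma}.
\end{align}
Assume this for the earlier windows. We have $\Theta_j\ge\Theta_{j-1}/2\ge\Theta_{j-2}/4$, and $G$ and its derivatives are bounded. So $\varphi=G(y_{\cdot-1})$ satisfies $|\varphi'_{s,t}|\lesssim h^\gamma$ and $|\varphi^\#_{s,t}|\lesssim h^{2\gamma}$. By \eqref{eq:sew},
\[
\Big|\int_s^t\varphi\,\d\bB-\varphi_sB_{s,t}\Big|\lesssim n_j\Theta_j^{-\gamma}h^{2\gamma}.
\]
The drift contributes at most $C(1+M_j+M_{j-1})h/\Theta_j$, and $|\varphi_sB_{s,t}|\lesssim n_j\Theta_j^{-\gamma}h^\gamma$. This proves \eqref{eq:local} for large $C_0$. Summing over subintervals also shows that $\int\varphi\,\d\bB$ oscillates by at most $Cn_j\Theta_j^{1-\gamma}$ on $J_j$.

The fundamental solution of the linear delay equation with matrices $A,A_1$ decays exponentially, together with its derivative. Variation of constants and integration by parts on each window therefore give
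\[
M_j\lesssim\sum_{1\le i\le j}e^{-c(j-i)}n_i\Theta_i^{1-\gamma}.
\]
By H\"older's inequality, $a_j=\max_{i\le j}\|\Theta_i\|_{L^p}$ satisfies $a_j\le\frac12a_j+C_p(1+a_j^{1-\gamma})$. So $\Theta_j$ is bounded in every $L^p$, uniformly in $j$. By \eqref{eq:local}, the same holds for $\cN_j$.

The Ces\`aro averages of the laws of $\theta^j(W,\bB,y)$ are thus tight for locally uniform convergence. Any limit point is $\theta$-invariant, has finite moments, and keeps $W$ a Brownian motion in the joint filtration. The equation is equivalent to the local expansion given by \eqref{eq:sew}. For a fixed bound on the remainders, this is a closed condition, so the limit solves the equation.

Finally, invariant events belong to every $\cF_t$, up to null sets. Hence $W$ remains a Brownian motion in the joint filtration under almost every ergodic component. Almost every component is therefore a stationary solution.
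\end{proof}

\begin{remark}
Condition \eqref{eq:ell} can be achieved by an arbitrarily small perturbation. Add to any equation of the form \eqref{eq:intro} the term
\[
\epsilon\,\d B^0_t+\epsilon\sum_{i=1}^n\arctan(y^i_{t-1})\,\d B^i_t,
\]
with new independent $\R^n$-valued fBms $B^0,\dots,B^n$. The left-hand side of \eqref{eq:ell} then dominates $\epsilon|p+\tilde p|$ and each $\epsilon|\arctan(v_i)p+\arctan(\tilde v_i)\tilde p|$. This gives \eqref{eq:ell} with $q=2$. For example, for all $a_1,\epsilon>0$ and $a_2\in\R$, Assumption \ref{ass} and Proposition \ref{prop:exist} cover the Mackey--Glass equation
\[
\d y_t=\Big(-a_1y_t+\frac{a_2\,y_{t-r}}{1+y_{t-r}^{10}}\Big)\d t+\epsilon\,\d B^0_t+\epsilon\arctan(y_{t-r})\,\d B^1_t .
\]
\end{remark}

\begin{remark}
The threshold in Theorem \ref{thm:main} can be arbitrarily high. Take $n=1$, $A=-1$, any $f\in C^4_b$, and
\[
G(v)=(\sigma\cos v,\ \sigma\sin v,\ 1,\ \arctan v).
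\]
Then $g\ge\sigma$. By Proposition \ref{prop:finite}, for each $m$ and all large $\sigma$, every stationary solution has $\lambda_1+\dots+\lambda_m>0$. For fixed $\sigma$, the sums eventually become negative, because $\lambda_l\to-\infty$.
\end{remark}

\appendix
\section{Local dimensions of restricted measures}

The density theorem can fail in infinite dimensions. The following standard facts replace it.

\begin{lemma}\label{lem:dim}
Let $\mu$ be a finite Borel measure on a separable pseudometric space, and let $S$ be a Borel set.
\begin{itemize}
\item[(i)] If $S$ has upper box dimension less than $a$, then for almost every $x\in S$ we have $\mu(S\cap B(x,\eps))\ge\eps^a$ for all small $\eps$.
\item[(ii)] Suppose that for almost every $x\in S$ we have $\mu(S\cap B(x,\eps))\le\eps^a$ for all small $\eps$. Then $\liminf_{\eps\to0}\log\mu(B(x,\eps))/\log\eps\ge a$ for almost every $x\in S$.
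\end{itemize}
\end{lemma}

\begin{proof}
(i) Choose $a'<a''<a$ with $a'$ above the box dimension. For large $j$, partition $S$ into at most $2^{ja'}$ Borel sets of diameter at most $2^{-j}$. The sets of measure less than $2^{-ja''}$ have total measure at most $2^{-j(a''-a')}$. The Borel--Cantelli lemma gives the claim.

(ii) Otherwise there are $a'<a$ and $S'\subset S$ of positive measure with two properties. The assumed bound holds on $S'$ for all $\eps\le\eps_0$. Each $x\in S'$ satisfies $\mu(B(x,\eps))\ge\eps^{a'}$ for arbitrarily small $\eps$. For $\eps_1<\eps_0/5$, the $5r$-covering lemma provides disjoint balls $B(x_i,r_i)$ of the second kind, with $r_i\le\eps_1$, whose fivefold enlargements cover $S'$. Then
\[
\mu(S')\le\sum_i(5r_i)^a\le5^a\eps_1^{a-a'}\sum_i\mu(B(x_i,r_i))\lesssim\eps_1^{a-a'}.
\]
Letting $\eps_1\to0$ gives a contradiction.
\end{proof}

\end{document}
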